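\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\dcl{\mathrm{dcl}}
\def\acl{\mathrm{acl}}
\def\bdd{\mathrm{bdd}}
\def\Cb{\mathrm{Cb}}
\def\tp{\mathrm{tp}}
\def\SU{\mathrm{SU}}
\def\PP{\mathcal P}
\newcommand{\ed}[1]{\langle #1\rangle}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title[One-basedness and definable groups]{One-basedness and definable
groups in supersimple theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}In a supersimple theory, a hyperdefinable group of ordinal
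rank is definable up to bounded index and a profinite kernel, and a group
configuration comes from a definable group action. Hence a non-trivial
one-based supersimple theory interprets an infinite abelian group.
\end{abstract}
\maketitle

\section{Introduction}
A simple theory is {\em trivial} if any three tuples which are pairwise
independent over some set are independent over it. A one-based stable
theory which is not trivial interprets an infinite group. This is a
consequence of Hrushovski's group configuration theorem \cite{hr} (see
\cite[Chapter 5]{pi}), which recovers a group action from a pattern of
dependences. For simple theories, Ben-Yaacov, Toma\v si\'c and Wagner
\cite{by,btw} obtained from such a configuration an {\em almost
hyperdefinable} group, in which equality need not be type-definable.
Assuming $4$-amalgamation, de Piro, Kim and Millar \cite{dkm} obtained a
hyperdefinable group, and Kim \cite{kim} its action. Definable groups were
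found in the $\omega$-categorical case \cite{dk,tw}. To our knowledge it
has remained open whether a non-trivial one-based theory of $\SU$-rank $1$
must interpret an infinite group.

We shall obtain definable groups in every supersimple theory. The main
result is Theorem \ref{elim}: the connected component of a hyperdefinable
group of ordinal rank is, modulo a profinite central subgroup, a subgroup
of bounded index in a definable group. Elimination of hyperimaginaries
\cite{bpw} does not give this directly, as it treats one complete type at a
time; the circle group, for instance, is hyperdefinable in every theory.
The work lies in showing that a connected group contains no circle and no
real line. We then prove that every group configuration comes from a
definable action of a definable group, with no amalgamation hypothesis
(Theorem \ref{gc}). Combined with Wagner's theorem that analyses preserve
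one-basedness \cite{wa04}, this shows that definable abelian groups account
for all non-triviality among types analysable in one-based types
(Corollaries \ref{abelian} and \ref{trivial}).

Several ideas are borrowed. Combining the independence theorem with
compactness to make non-forking an open condition comes from the study of
low theories \cite{bu,sh}. The doubling of vertices in Section
\ref{simplices} is a form of the blow-up of \cite{btw}. Measuring
associativity by the size of triangulated diagrams, as we do in Section
\ref{tilings} to reach a group to which Theorem \ref{elim} applies, was
suggested by work of Gowers and Long \cite{gl}.

The theory $T$ is supersimple throughout, and \cite{wa00} is our general
reference. Tuples may be hyperimaginary, but a {\em definable} or {\em
type-definable} group lives in a single sort of $T^{eq}$. By \cite{bpw}
every hyperimaginary is interdefinable with a sequence of imaginaries, so
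we can name the bounded closure of any set. We use freely the independence
theorem over boundedly closed sets, and the fact that for a complete type
$q$ the condition ``$a\models q$ and $a\ind b$'' is type-definable in
$(a,b)$.

\section{Hyperdefinable groups}
We need the following results of Wagner; see \cite[Sections 4.3--4.5, 5.4
and 5.5]{wa00} and \cite{wa01}.
\begin{fact}\label{groups} Let $G$ be a group hyperdefinable over
$\emptyset$, and suppose $\bdd(\emptyset)=\dcl(\emptyset)$.
\begin{enumerate}
\item There is a least $\emptyset$-hyperdefinable subgroup $G^\circ$ of
bounded index. It is normal, and $G/G^\circ$ is a compact group in the logic
topology. If $p$ is a generic type, every generic element of $G^\circ$ is
$x^{-1}x'$ for some independent $x,x'\models p$.
\item If $S\subseteq G$ is non-empty and $\emptyset$-hyperdefinable, and
$s^{-1}s'\in S$ for all independent $s,s'\in S$, then $S\cdot S$ is a
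hyperdefinable subgroup whose generic elements lie in $S$.
\item If $\SU(G)=\omega^\alpha n+\gamma$ with $\gamma<\omega^\alpha$, then
$G$ has an $\emptyset$-hyperdefinable normal subgroup $H$ with
$\SU(H)=\omega^\alpha n$ and $\SU(G/H)<\omega^\alpha$.
\item A type-definable group is an intersection of definable groups, and has
bounded index in one of them.
\end{enumerate}\end{fact}

Until Theorem \ref{elim}, a model is named, and $G=G^\circ$ is an
$\emptyset$-hyperdefinable group with $\SU(G)<\infty$. We call a set {\em
closed} if it is hyperdefinable over $\emptyset$, and {\em open} if its
complement is closed. Thus topological terms refer to the compact Hausdorff
spaces of types over $\emptyset$.

Fix a generic type $p$. We identify a realization $x$ of $p$ with a sequence
of imaginaries interdefinable with it. If $x^*$ is a finite subtuple with
$\SU(x/x^*)$ minimal, then $x\in\acl(x^*)$. We fix such a subtuple; it may
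be enlarged at will. Let $\PP$ be the closed set of independent pairs
$P=(x,x')$ of realizations of $p$, and put $[P]=x^{-1}x'$.

\begin{lemma}\label{lc} The identity has an open neighbourhood
$W\subseteq Z(G)\cap\dcl(\emptyset)$.\end{lemma}
\begin{proof} The set
$$C=\{(x^{-1}x')^{-1}(w^{-1}w'):\ x,x',w,w'\models p,\
w'^*\notin\acl(xx'w)\}$$
is closed, and $1\notin C$. Let $g\notin C$, and take $h$ generic over $g$.
By Fact \ref{groups}(1) there are $P=(x,x')$ and $Q=(w,w')$ in $\PP$ with
$[P]=h$ and $[Q]=hg$, and we may assume $P\ind g$ and $w\ind Pg$. Then
$g\ind Pw$. But $w'\in\acl(Pw)$ as $g\notin C$, so $g\in\bdd(Pw)$. Hence
$g\in\dcl(\emptyset)$.

Let $W$ be the complement of the closed set of all conjugates of elements
of $C$. The conjugacy class of any $g\in W$ lies in $\dcl(\emptyset)$. So its
centralizer is closed of bounded index, and equals $G$.\end{proof}

It follows that $L(G)=Z(G)\cap\dcl(\emptyset)$ is open in $G$. As the type of
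a pair of its elements is determined by the types of the coordinates,
$L(G)$ is a locally compact topological group.

\begin{lemma}\label{quot} If $N$ is a compact open subgroup of $L(G)$, then
$G/N$ is hyperdefinably isomorphic to a type-definable group.\end{lemma}
\begin{proof} Write $G$ as a quotient $\pi:Y\to G$ of a type-definable set
of real tuples. Both $N$ and $G\setminus N$ are closed, so the relation
$\pi(v)N=\pi(v')N$ is given on $Y$ by a formula. By compactness this formula
is an equivalence relation on a definable superset of $Y$.\end{proof}

We therefore want to show that $L(G)$ is totally disconnected. This will
involve quantifying over a formula in $p$, so we first control the other
realizations of such a formula.

\begin{lemma}\label{rank} There is a formula $X\in\tp(x^*)$ all of whose
realizations have $\SU$-rank at most $\SU(G)$.\end{lemma}
\begin{proof} Let $\pi:Y\to G$ be as above. Call a formula $\rho(z,v)$ with
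parameters, where $z$ is finite, a {\em chart} if
\begin{itemize}
\item for every $v\in Y$ there is $z$ with $\rho(z,v)$, and
\item $\rho(z,v)\wedge\rho(z,v')$ implies $\pi(v)^{-1}\pi(v')\in W$, for
$v,v'\in Y$.
\end{itemize}
By compactness, the formula equating $z$ with a large enough finite subtuple
of $v$ is a chart. By supersimplicity there are a set $A$ and a chart $\rho$
over $A$ such that for no chart $\rho'$ does $\exists v\,\rho'$ both imply
$\exists v\,\rho$ and divide over $A$.

Let $\mu(a,v,w)$ be the partial type saying that $a\models p$, that
$v,w\in Y$, and that $\pi(w)=a\pi(v)$. Consider $v,v',v''\in Y$ with
$\pi(v'')=\pi(v)\pi(v')^{-1}$, and suppose
\begin{equation}\label{two}
\mu(a,v,w)\wedge\mu(a',v',w')\wedge\rho(z,w)\wedge\rho(z,w').
\end{equation}
Then $a'\pi(v')\in a\pi(v)W$. By Lemma \ref{lc} this yields
\begin{enumerate}
\item[(i)] $a'^*\in\acl(av'')$, and
\item[(ii)] $\pi(v)^{-1}\pi(v')\in W$ in case $a=a'$.
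\end{enumerate}
Both conclusions are open conditions. So for $v,v',v''$ as above they still
hold when $\mu$ is replaced in (\ref{two}) by a suitable finite part
$\mu_0$. By compactness again, there is $\varphi\in p$ such that
$\exists wz\,[\mu_0(a,v,w)\wedge\rho(z,w)]$ holds for all $a\models\varphi$
and $v\in Y$.

Let $a\models\varphi$; to compute its rank we may assume $a\ind A$. For every
formula $\eta$ containing $Y$, it follows from (ii) that
$$\rho_\eta(z,v)=\eta(v)\wedge\exists w\,[\mu_0(a,v,w)\wedge\rho(z,w)]$$
is a chart. Hence $\exists v\,\rho_\eta$ does not divide over $A$. If $a,a'$
start a Morley sequence over $A$, compactness now gives $v,v'\in Y$ and
$w,w',z$ satisfying (\ref{two}) with $\mu_0$ for $\mu$. Put
$g=\pi(v)\pi(v')^{-1}$, and choose $v''\in\pi^{-1}(g)$ with $v''\ind_gaa'$.
Then (i) implies $a'^*\in\bdd(ag)$, so
$\SU(a^*)=\SU(a'^*/a)\le\SU(G)$. Let $X$ be the projection of
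$\varphi$.\end{proof}

\begin{proposition}\label{mono} If $\SU(G)=\omega^\alpha n$ with
$0<n<\omega$, then $L(G)$ is totally disconnected.\end{proposition}
\begin{proof} Given an open neighbourhood $W_0\subseteq W$ of $1$, we shall
find a clopen set $K$ with $1\in K\subseteq W_0$.

By Fact \ref{groups}(1) there are independent $f,x\models p$ with
$fx\models p$; put $r=\tp(f,x,fx)$. For $U\in r$ and pairs $P=(x,x')$ and
$Q=(w,w')$, let $\chi(u;P,Q)$ be the formula
$$\exists fgu'\,[U(f,x,u)\wedge U(f,x',u')\wedge U(g,w,u)\wedge
U(g,w',u')].$$
If all four triples realize $r$, then $x^{-1}x'=u^{-1}u'=w^{-1}w'$. So by
compactness we can choose $U$ such that $[P]^{-1}[Q]\in W_0$ whenever
$P,Q\in\PP$ and $\chi(u;P,Q)$ is consistent. Enlarge $x^*$ to contain all
coordinates occurring in $U$, and take $X$ from Lemma \ref{rank}. Strengthen
$U$ so that it says that its three arguments lie in $X$ and that each is
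algebraic over the other two. From now on $e,f,g,u,u'$ range over $X$, and we
omit the stars on realizations of $p$.

Call $u\in X$ {\em large} over $A$ if $\SU(u/A)=\SU(G)$. This implies
$u\ind A$, and is preserved under non-forking extension and under
interalgebraicity over $A$. Let $Z$ be the set of $b=(P,Q)\in\PP^2$ such that
$\chi(u;b)$ has a solution which is large over $b$.

\begin{claim}\label{clopen} $Z$ is closed, and open in $\PP^2$.\end{claim}
Let $b\in Z$, with large solution $u$, and take $f$ with $U(f,x,u)$. Then $f$
is large over $b$, so $f\ind x$. Choose $ey\equiv_ufx$ with $ey\ind_ub$. Then
$$\chi(u;b),\qquad U(e,y,u),\qquad y\models p,\qquad y\ind eb.$$
Conversely these conditions make $u$ large over $eb$. Hence $Z$ is closed.

Keep $b,u,f$, and let $y_0,b_0,\dots,y_n,b_n$ be independent, with
$y_i\models p$ and $b_i\equiv b$. The independence theorem gives
$u_i\ind y_ib_i$ with $u_iy_i\equiv ux$ and $u_ib_i\equiv ub$. Choose $e_i$
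with $e_iu_iy_i\equiv fux$; it is large over $y_ib_i$. Amalgamating the types
$\tp(e_i/y_ib_i)$, we obtain
\begin{equation}\label{meet}
\exists e\,\bigwedge_{i\le n}\exists u\,[U(e,y_i,u)\wedge\chi(u;b_i)].
\end{equation}
Now consider the sequences $y_0,b_0,\dots,y_n,b_n$ with $y_i\models p$ in
which the type of each term over its predecessors is finitely satisfiable in
the named model. They are independent, and form a closed set. So there is
$\theta\in\tp(b)$ such that (\ref{meet}) holds for every such sequence in
which all $b_i$ satisfy $\theta$.

Let $b'\in\PP^2$ satisfy $\theta$. Choose such a sequence with
$b_i\equiv b'$, and take $e$ from (\ref{meet}). If every $y_i$ forked with
$e$ over $\bar b$, we should have $\SU(y_i/e\bar b)<\omega^\alpha n$ for all
$i$, and the Lascar inequalities would give
$$\begin{aligned}\omega^\alpha n(n+1)=\SU(\bar y/\bar b)
&\le\SU(\bar y/e\bar b)\oplus\SU(e)\\
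&<\omega^\alpha\big((n-1)(n+1)+n+1\big),\end{aligned}$$
which is absurd. So $y_i\ind e\bar b$ for some $i$, and the corresponding
solution of $\chi(u;b_i)$ is large over $b_i$. Thus $b'\in Z$, proving the
claim.

\smallskip
Write $P\to Q$ if $(P,Q)\in Z$ and $w\ind P$, and put
$$K=\{[P]^{-1}[Q]:P\to Q\}.$$
This is a closed subset of $W_0$. It contains $1$: given $P\in\PP$, two
applications of the independence theorem produce $f,g\models p$ such that
$x,x',f,g$ are independent and the four triples in $\chi$ realize $r$, where
$u=fx$, $u'=fx'$ and $Q=(g^{-1}u,g^{-1}u')$.

\begin{claim}\label{free} For all $l\in K$ and all $P_1\in\PP$ there is $Q_1$
with $P_1\to Q_1$ and $[Q_1]=[P_1]\,l$.\end{claim}
Choose $P\to Q$ with $[Q]=[P]\,l$, and witnesses $f,g,u,u'$ with $u$ large
over $PQ$. Then $f$ is large over $PQ$, so $x,x',w,f$ are independent. As $g$
and $w$ are interalgebraic over $u\in\acl(xf)$, the element $g$ is large over
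$Pf$. So $x,x',f,g$ are independent. Put $\gamma=wx^{-1}$. Since $l$ is
central, $w'x'^{-1}=\gamma l$, and therefore
$$\gamma\in\bdd(xfg)\cap\bdd(x'fg)=\bdd(fg).$$
Let $P_1=(x_1,x_1')$. By the independence theorem there is
$f_1g_1\gamma_1\ind P_1$ with $f_1g_1\gamma_1x_1\equiv fg\gamma x$ and
$f_1g_1\gamma_1x_1'\equiv fg\gamma x'$. Put $w_1=\gamma_1x_1$ and
$w_1'=\gamma_1lx_1'$, and let $u_1$ and $u_1'$ correspond to $u$ and $u'$
under the first and second equivalence, respectively. Then $Q_1=(w_1,w_1')$
satisfies $\chi(u_1;P_1,Q_1)$ and $[Q_1]=[P_1]\,l$. As $f_1$ is large over
$P_1$, so is $u_1$; as $g_1$ is large over $P_1f_1$, so is $w_1$. Hence
$Q_1\in\PP$, we have $w_1\ind P_1$, and $u_1$ is large over $P_1w_1$, thus
over $P_1Q_1$. This proves the claim.

\begin{claim}\label{inv} Suppose $P\to Q$, and put $B=\bdd([Q])$. If
$P_1\equiv_BP$ and $w\ind P_1$, then $P_1\to Q$.\end{claim}
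Note that $B=\bdd([P])$ and $Q\in\dcl(Bw)$, so $P\ind_BQ$ and $P_1\ind_BQ$.
Take witnesses $u,u'$ for $P\to Q$. As $u\ind PQ$ we have
$$u'\in\bdd(uP)\cap\bdd(uQ)=\bdd(uB),$$
whence $uu'\ind_BPQ$. The independence theorem over $B$ gives
$u_1u_1'\ind_BP_1Q$ with $u_1u_1'P_1\equiv_Buu'P$ and
$u_1u_1'Q\equiv_Buu'Q$. Then $u_1$ satisfies $\chi(u;P_1,Q)$, and is large
over $P_1Q$. This proves the claim.

\smallskip
It remains to see that $K$ is open. If not, some $l\in K$ is the limit, along
an ultrafilter, of elements $l_i\in L(G)\setminus K$. Fix a generic $h$, put
$B=\bdd(h)$, and choose $P_i\in\PP$ with $[P_i]=hl_i^{-1}$. Let $P$ realize
the limit of $\tp(P_i/B)$. Then $P\in\PP$ and $[P]=hl^{-1}$, so Claim
\ref{free} gives $Q=(w,w')$ with $P\to Q$ and $[Q]=h$. Moving the $P_i$ over
$B$, we may assume $w\ind P_i$ for all $i$. Let $P_\infty$ realize the limit
of $\tp(P_i/BQ)$. Then $P_\infty\equiv_BP$ and $w\ind P_\infty$, so
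$P_\infty\to Q$ by Claim \ref{inv}. By Claim \ref{clopen} we have $P_i\to Q$
for some $i$. Thus $l_i\in K$, a contradiction.\end{proof}

\begin{proposition}\label{td} $L(G)$ is totally disconnected, whatever the
ordinal $\SU(G)$.\end{proposition}
\begin{proof} We use induction on $\SU(G)$; a connected group of rank $0$ is
trivial. Let $L_0$ be the component of the identity in the topological group
$L(G)$, and take $H$ as in Fact \ref{groups}(3), with $n>0$. The image of
$L_0$ in $L(G/H)$ is connected, so $L_0\le H$ by induction. If
$L_0\le H^\circ$, then $L_0\le L(H^\circ)$ is trivial by Proposition
\ref{mono}.

Otherwise $L_0$ has a non-trivial connected central image in the compact
group $H/H^\circ$. It acts by non-trivial scalars in some irreducible unitary
representation. Taking the determinant, we get a continuous character
$\lambda:H\to H/H^\circ\to S^1$ with $\lambda(L_0)=S^1$.

For $g\in G$ put $\lambda_g(h)=\lambda(h^g)$. We check that the closed
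subgroup $\lambda_g(H^\circ)$ of $S^1$ is finite. By Proposition \ref{mono}
and van Dantzig's theorem, $L(H^\circ)$ has a profinite open subgroup $N$.
Then $\lambda_g(N)$ is finite, and $H^\circ/N$ is type-definable by Lemma
\ref{quot}. The kernel of the induced map $H^\circ/N\to S^1/\lambda_g(N)$ is
type-definable of bounded index, hence an intersection of subgroups of finite
index by Fact \ref{groups}(4). Since a circle is divisible, the map is not
onto, as required.

The union of the groups $\lambda_g(H^\circ)$ for $g\in G$ is the image under
$\lambda$ of a closed set, so it is closed. As it consists of torsion points,
it lies in a finite subgroup $F$ of $S^1$. Put
$H_1=\bigcap_{g\in G}\lambda_g^{-1}(F)$. This is a normal subgroup of $G$
containing $H^\circ$. It corresponds to a closed subgroup of $H/H^\circ$, and
so it is closed. Since $\SU(G/H_1)=\SU(G/H)$, induction gives $L_0\le H_1$.
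But then $\lambda(L_0)\subseteq F$, a contradiction.\end{proof}

\begin{theorem}\label{elim} Let $G$ be a group of ordinal $\SU$-rank,
hyperdefinable over a model $M$ of a supersimple theory, and let $G^\circ$ be
its connected component over $M$. Then $G^\circ$ has a bounded, profinite,
central, $M$-hyperdefinable subgroup $N$ such that $G^\circ/N$ is
hyperdefinably isomorphic to a type-definable subgroup of bounded index in a
definable group. Moreover, $G^\circ$ is the inverse limit of such
quotients.\end{theorem}
\begin{proof} By Proposition \ref{td} and van Dantzig's theorem, the
profinite open subgroups $N$ of $L(G^\circ)$ form a basis at the identity.
Apply Lemma \ref{quot} and Fact \ref{groups}(4) to them. Their intersection
is trivial, and $G^\circ$ maps onto the inverse limit by
compactness.\end{proof}

\section{Simplices}\label{simplices}
We now drop the notation of the last section. The following notions are
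stated over $\emptyset$, and relativize to any set of parameters.

\begin{definition} A {\em triangle} is a pairwise independent triple in which
each term is bounded over the other two. A {\em simplex} on a finite set $V$
is a family of {\em edges} $e_{uv}=e_{vu}$, for distinct $u,v\in V$, such that
any three vertices span a triangle and the edges at some vertex are
independent. It is {\em marked} by $(x_v:v\in V)$ if
\begin{itemize}
\item each $x_v$ is independent of the family of all edges,
\item $x_u$ and $x_v$ are interbounded over $e_{uv}$, and
\item $e_{uv}$ is interbounded with $\Cb(x_ux_v/e_{uv})$.
\end{itemize}
A {\em group configuration} is a marked simplex on $\{1,2,3\}$, consisting of
six imaginaries, in which all triples other than the edge triangle and the
three triples $(e_{ij},x_i,x_j)$ are independent.\end{definition}

This is the usual notion. The condition on canonical bases is a
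normalization, achieved by replacing each edge by the canonical base in
question \cite[Fact 2.2]{dkm}.

If $(a,b,c)$ is a triangle, then in an independent family containing $a$ and
$b$ we may replace $b$ by $c$. Similarly, if $a\in\bdd(A)$ and $b\ind A$,
then $c\ind A$. We refer to both steps as {\em sliding}. For instance, the
edges of any spanning tree of a simplex are independent, by sliding.

The next lemma is a standard computation; compare \cite[Lemma 2.3]{dkm}.
\begin{lemma}\label{dup} Consider a marked simplex on $V$, where $|V|\ge3$,
and let $v\in V$. Let $C$ be the bounded closure of the edges and marks on
$V\setminus\{v\}$, and let $(x_{v'},e_{v'u}:u\ne v)$ be a $C$-independent
$C$-conjugate of $(x_v,e_{vu}:u\ne v)$. Then for a suitable $e_{vv'}$ we get a
marked simplex on $V\cup\{v'\}$.\end{lemma}
\begin{proof} Let $E$ be the family of all edges, old and new. For
$u\in V\setminus\{v\}$ we have $e_{v'u}\ind Ce_{vu}$, so $x_u$ and the edges
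at $u$ are independent. These edges bound $E$. Hence $x_u\ind E$, and it
follows that $x_v\ind E$ and $x_{v'}\ind E$.

Put $h=\Cb(x_vx_{v'}/E)$. The marks $x_v$ and $x_{v'}$ are interbounded over
$e_{vu}e_{v'u}$. So $h\in\bdd(e_{vu}e_{v'u})$, and they are interbounded
over $h$. Then $x_{v'}\in\bdd(x_ue_{vu}h)$, which gives
$$e_{v'u}\in\bdd(\Cb(x_ux_{v'}/E))\subseteq\bdd(e_{vu}h).$$
Likewise $e_{vu}\in\bdd(e_{v'u}h)$. Finally take $w\in V\setminus\{u,v\}$.
Sliding $e_{uw}$ shows that each of $e_{vu}$ and $e_{v'u}$ is independent of
$e_{vw}e_{v'w}$, hence of $h$. So $e_{vv'}=h$ will do.\end{proof}

Fix a group configuration, and use Lemma \ref{dup} to extend it to a marked
simplex on $\{0,1,2,3,0',1',2',3'\}$. Put
$B=\bdd(e_{00'}e_{11'}e_{22'}e_{33'})$. Then $B$ is independent of the marked
simplex on $\{0,1,2,3\}$. We call $0,1,2,3$ the {\em colours}. For distinct
colours $i,j$ let $E_{ij}$ enumerate $\bdd(Be_{ij})$, and put
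$p_{ij}=\tp(E_{ij}/B)$. Any realization of $p_{ij}$ has coordinates
corresponding to the $e_{uv}$ with $u\in\{i,i'\}$ and $v\in\{j,j'\}$; we use
the same names for them.

\begin{definition} A {\em face} of distinct colours $i,j,k$ is a triple of
realizations of $p_{ij},p_{ik},p_{jk}$ which is a triangle over $B$, and in
which $(e_{uv},e_{uw},e_{vw})$ is a triangle over $\emptyset$ for all
$u\in\{i,i'\}$, $v\in\{j,j'\}$ and $w\in\{k,k'\}$.\end{definition}

\begin{lemma}\label{des} Consider six edges realizing the types $p_{ij}$.
Suppose that the three edges at some vertex are independent over $B$, and
that the three triples through this vertex are faces. Then the fourth triple
is a face.\end{lemma}
\begin{proof} This is Desargues' argument. Say the vertex is $0$. The four
$e_{ii'}$ and $e_{01},e_{02},e_{03}$ are independent over $\emptyset$, so by
sliding the seven $e_{0u}$ are independent. Let $u\in\{1,1'\}$,
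$v\in\{2,2'\}$ and $w\in\{3,3'\}$. Sliding again,
$e_{0u},e_{0'u},e_{uv},e_{uw}$ are independent. Therefore
$$e_{vw}\in\bdd(e_{0u}e_{uv}e_{uw})\cap\bdd(e_{0'u}e_{uv}e_{uw})
=\bdd(e_{uv}e_{uw}).$$
By symmetry $(e_{uv},e_{uw},e_{vw})$ is a triangle. So each edge of the
fourth triple is bounded over $B$ and the other two. Their pairwise
independence over $B$ follows by sliding over $B$.\end{proof}

\section{Tilings}\label{tilings}
From now on $B$ is named. In a graph with coloured vertices, $\ed{uv}$ denotes
the label of the edge $uv$. It will always realize $p_{ij}$, where $i$ and $j$
are the colours of $u$ and $v$.

\begin{definition} A {\em tile} is the type of a simplex on $\{0,1,2,3\}$
whose four triples are faces. The types of these faces are its {\em sides}.
The tile $\tp(E_{ij}:i<j)$ and its sides are {\em blank}. Let $\ell$ be the
greatest function from types of faces to $\mathbb N\cup\{\infty\}$ which
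vanishes on the blank sides and satisfies
$$\ell(t)\le1+\ell(t_1)+\ell(t_2)+\ell(t_3)$$
whenever $t,t_1,t_2,t_3$ are the sides of a tile. A face is {\em flat} if
$\ell$ is finite on its type.\end{definition}

Thus $\ell(t)$ is the least number of tiles in a tree deriving $t$ from
blank sides. We shall bound the finite values of $\ell$. Note that any three
types of faces which omit different colours are sides of a tile. Indeed, the
independence theorem gives three independent edges at the common colour with
the required types of pairs, and Lemma \ref{des} applies.

Take a path $y_0\dots y_m$ coloured alternately $0$ and $1$, and a path
$z_0\dots z_n$ coloured alternately $2$ and $3$, each starting with either
colour. An {\em $(m,n)$-tiling} puts a tile on each quadruple
$y_iy_{i+1}z_jz_{j+1}$, so that tiles agree on the triples they share. Its
{\em size} is $m+n$. We draw it as a rectangle with $m$ rows and $n$ columns,
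in which the triples $y_iz_jz_{j+1}$ are horizontal sides and the triples
$y_iy_{i+1}z_j$ are vertical sides. Reversing a path shows that the mirror
image of a tiling is a tiling, and any tile can be placed next to its own
mirror image.

\begin{lemma}\label{hook} Consider an $(m,n)$-tiling, with $m,n\ge3$ odd.
Then there is an L-shaped chain of $m+n+1$ tiles, consisting of a row whose
long sides are the top and bottom borders of the tiling, a corner tile, and a
column whose long sides are the left and right borders. The remaining four
outer sides of the chain are blank.\end{lemma}
\begin{proof} We realize the tiling, and close both paths up to cycles.

Choose independent edges $\ed{y_0z_j}$ for $j\le n$, together with edges
$\ed{z_jz_{j+1}}$ for $j<n$ and $\ed{z_nz_0}$, so that the triples
$y_0z_jz_{j+1}$ have their prescribed types and $y_0z_nz_0$ is blank. This is
done by extension, using the independence theorem for $\ed{y_0z_n}$. Put
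$\Pi=(\ed{z_jz_{j+1}}:j<n)$. We add the vertices $y_i$ in turn, keeping the
edges $\ed{y_iz_0}$ and those in $\Pi$ independent.

Suppose $y_i$ has been added. The edges $\ed{y_iz_j}$, $j\le n$, are
independent by sliding. Let $F_j$ be the bounded closure of the first $j+1$
of them. By induction on $j$ we find edges from $y_{i+1}$ to
$y_i,z_0,\dots,z_j$ which realize the first $j$ tiles of the row, with
$\ed{y_iy_{i+1}}\ind F_j$; for $j=0$ we just realize its left side. For the
inductive step put $e=\ed{y_iz_j}$, and let $F$ be the face $y_iz_jz_{j+1}$.
Then $e$ is boundedly closed and $F_j\ind_eF$. For the pair
$(\ed{y_iy_{i+1}},\ed{y_{i+1}z_j})$ we have one type over $F_j$ by induction,
and one over $F$ from the next tile. They agree over $e$ and do not fork over
it, so the independence theorem amalgamates them. The other edges at
$y_{i+1}$ are carried along by automorphisms.

At the end of the row we have $\ed{y_{i+1}z_0}\ind F_n$. Move the new edges
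over $F_n$ to make $\ed{y_{i+1}z_0}$ independent of all earlier edges. In the
last row we have $\ed{y_0z_0}\ind F_n$, so by the independence theorem we can
also prescribe the type of $\ed{y_mz_0}$ over $\ed{y_0z_0}$. We do this so
that $y_my_0z_0$ is blank for some edge $\ed{y_my_0}$.

For $j<n$, sliding along $\Pi$ shows that $\ed{y_0z_j}$, $\ed{y_mz_j}$ and
$\ed{z_jz_{j+1}}$ are independent. By Lemma \ref{des} at $z_j$ and induction
on $j$, each $y_my_0z_jz_{j+1}$ realizes a tile. This is the row. Next, put
$y_{m+1}=y_0$. For $i\le m$ the edges $\ed{y_iz_0}$, $\ed{y_iz_n}$ and
$\ed{y_iy_{i+1}}$ are independent by sliding. By Lemma \ref{des} at $y_i$ and
induction on $i$, each $y_iy_{i+1}z_nz_0$ realizes a tile. This gives the
column and, for $i=m$, the corner. The four remaining outer sides are
$y_my_0z_0$ and $y_0z_nz_0$, each taken twice.\end{proof}

A {\em strip} is a single row with blank top and bottom, or a single column
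with blank left and right borders.
\begin{lemma}\label{strip} If a strip of length $n$ has ends $t$ and $t'$,
then $\ell(t')\le\ell(t)+4\lceil\sqrt n\rceil+7$.\end{lemma}
\begin{proof} By symmetry, suppose the strip is a row. Put
$k=\lceil\sqrt n\rceil$. At a cost of less than $2k$ we may assume that its
length is $2kq$, with $0<2q\le k$. Cut it into $2q$ pieces of length $k$.
Reverse every second piece, and stack the pieces, turning them upside down
where the colours require it. Consecutive rows now have equal ends,
alternately on the right and on the left.

Cap each such pair of equal ends by two tiles. The lower one has the given
inner side, and blank outer and bottom sides; the upper one is its mirror
image. The ends $t$ and $t'$ are both on the left. Attach to each a tile with
blank top and bottom, and call the new outer sides $s$ and $s'$. We obtain a
$(2q,k+2)$-tiling whose boundary is blank except for $s$ and $s'$. Add a blank
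row at the top, and if necessary a blank column on the right, to make the
dimensions odd.

Lemma \ref{hook} gives a chain of at most $2k+5$ tiles whose outer sides
are blank except for $s$ and $s'$. Working from both ends of the chain towards
$s'$, we get $\ell(s')\le\ell(s)+2k+5$. Finally $\ell(s)\le\ell(t)+1$ and
$\ell(t')\le\ell(s')+1$.\end{proof}

\begin{lemma}\label{layout} If $\ell(t)=k<\infty$, there is a tiling of size
at most $12k+2$ which has $t$ as one boundary side, all others being
blank.\end{lemma}
\begin{proof} A tiling can be extended upwards by two rows, without changing
its top border and with blank new sides on the left and right: add a row of
tiles with blank vertical sides, followed by its mirror image. The same holds
in the other three directions.

We use induction on $k$. For $k=0$ take the blank tile. Otherwise there is a
tile with sides $t,t_1,t_2,t_3$ and $\sum\ell(t_i)=k-1$. Start with this
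tile, and cover the sides $t_i$ in turn by the tilings $R_i$ given by
induction, as follows. Suppose $t_i$ lies on the right border of the current
tiling $R$; the rest of this border is blank. Reflect $R_i$ so that $t_i$ is
on its left border and the two rows containing $t_i$ are coloured alike.
Extend $R$ upwards and downwards, two rows at a time, until it reaches at
least as far as $R_i$. Then fill up $R_i$ with blank rows, and glue. The size
of the result is at most the sum of the two sizes plus $2$. So the final size
is at most $2+\sum(12\ell(t_i)+4)=12k+2$.\end{proof}

\begin{proposition}\label{flat} The flat faces of given colours form a
type-definable set. If the three given faces in Lemma \ref{des} are flat, so
is the fourth.\end{proposition}
\begin{proof} The second assertion holds by definition. By Lemma \ref{des}
and induction on $k$, the condition $\ell\le k$ is type-definable. So it
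suffices to bound the finite values of $\ell$.

Let $\ell(t)=k<\infty$. Pad the tiling from Lemma \ref{layout} with blank tiles
so that Lemma \ref{hook} applies; its size is then at most $12k+6$. Apart
from the corner and the tile carrying $t$, the resulting chain consists of at
most three strips. Working from both ends towards $t$ and using Lemma
\ref{strip}, we obtain
$$k\le2+3\,(4\lceil\sqrt{12k+6}\rceil+7).$$
This bounds $k$.\end{proof}

\section{Group configurations}
Let $\Gamma$ be a finite connected graph, properly coloured by $0$ and $1$,
with edges labelled by realizations of $p_{01}$. We also write $\Gamma$ for
the family of its labels.

\begin{definition} A {\em cone} over $\Gamma$ is a new vertex $d$ of colour
$2$ or $3$, with {\em spokes} $\ed{dv}$ to all vertices of $\Gamma$, such that
$duv$ is flat for every edge $uv$, and some spoke is independent of $\Gamma$.
(By sliding, every spoke then is.)\end{definition}

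\begin{lemma}\label{cone} Let $\Theta$ be a spanning tree of $\Gamma$ whose
edges are independent. Then $\Theta$ has cones of both colours. Suppose that
for some cone $d$ over $\Theta$ the triple $duv$ is flat for all edges $uv$ of
$\Gamma$. Then $\Gamma\subseteq\bdd(\Theta)$, and every cone over $\Theta$ is a
cone over $\Gamma$.\end{lemma}
\begin{proof} Cones are built one leaf at a time. When an edge $uv$ is added
at $u$, the independence theorem lets $\ed{du}$ keep its type over the old
tree, and form part of a blank face with $\ed{uv}$.

Let $d'$ be a cone over $\Theta$ whose colour differs from that of $d$, and
fix a vertex $o$. By the independence theorem we may move $d'$ over
$\bdd(\Theta)$ so that $\ed{d'o}\ind\Theta\ed{do}$, and $dd'o$ is blank for
some edge $\ed{dd'}$. By sliding, $\ed{du}$, $\ed{d'u}$ and the edges of
$\Theta$ are independent for each $u$, and so are all edges at $d$. Applying
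Proposition \ref{flat} along $\Theta$, we see that $dd'u$ is flat for all $u$.
Applying it at $d$, we see that $d'uv$ is flat for all edges $uv$ of $\Gamma$.
Hence
$$\Gamma\subseteq\bdd(\Theta\ed{do})\cap\bdd(\Theta\ed{d'o})=\bdd(\Theta).$$
So the move fixed $\Gamma$, and the original $d'$ is a cone over $\Gamma$. For
cones of the same colour as $d$, repeat the argument starting from
$d'$.\end{proof}

We shall apply the hyperdefinable group chunk theorem
\cite[Theorem 4.7.1]{wa00}.
\begin{fact}\label{chunk} Let $S$ be a hyperdefinable set, and $\star$ a
hyperdefinable map from independent pairs in $S$ to $S$, both over
$\emptyset$. Suppose that for all independent $a,b,c\in S$:
\begin{itemize}
\item $a\star b$ is independent of each of $a$ and $b$;
\item $(a\star b)\star c=a\star(b\star c)$;
\item there are $d,d'\in S$, each independent of $a$ and of $b$, with
$a\star d=d'\star a=b$.
\end{itemize}
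Then $S$ embeds hyperdefinably in the set of generic elements of an
$\emptyset$-hyperdefinable group, so that $\star$ becomes the group
law.\end{fact}

Now let $\PP$ be the set of independent pairs of realizations of $p_{01}$. We
view $P=(x,x')\in\PP$ as a path $o\,v\,o'$ with ends of colour $0$.
\begin{lemma}\label{group} There are a hyperdefinable group and a
hyperdefinable map $P\mapsto[P]$ from $\PP$ to its generic elements, such that:
\begin{enumerate}
\item $(x,x',[x,x'])$ is a triangle;
\item $[x,x'][x',x'']=[x,x'']$ for independent $x,x',x''$;
\item if $d$ is a cone over $P$, then $[P]\in\bdd(\ed{do}\ed{do'})$.
\end{enumerate}\end{lemma}
\begin{proof} For $P=(x,x')$ and $Q=(u,u')$, write $P\sim Q$ if $x,x',u$ are
independent and the square obtained by gluing the two paths at $o$ and $o'$
has a cone. This is type-definable by Proposition \ref{flat}. If it holds,
then sliding shows that the four spokes are independent, and hence that any
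three sides are. By Lemma \ref{cone} they bound the fourth. So $\sim$ is
symmetric, and is preserved by reversing both pairs. Moreover:
\begin{enumerate}
\item[(a)] If $P\sim R\sim Q$ and $u\ind PR$, then $P\sim Q$.
\item[(b)] If $(x,x')\sim(u,u')$ and $(x',x'')\sim(u',u'')$, where
$x,x',x'',u'$ are independent, then $(x,x'')\sim(u,u'')$.
\item[(c)]ery cone $d$ over $P$ has the following property: if
$F=(\ed{do},\ed{do'})$ and $Q$ is an $F$-independent $F$-conjugate of $P$, then
$P\sim Q$.
\end{enumerate}
In (a) and (b) two squares share a path of length $2$, which extends to a
spanning tree of their union with independent edges. By Lemma \ref{cone} a
cone over this tree is a cone over both squares, and so over the third. In
(b) we also have $u\ind_{xx'}x''$, whence $u\ind xx'x''$. In (c), sliding gives
$x\ind F$, so $u\ind FP$. Thus $d$ extends to a cone over the tree $x,x',u$
with all four triples flat, and Lemma \ref{cone} applies.

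Suppose $P_0\sim\dots\sim P_k$. By (c) there is $R\sim P_0$ whose first
coordinate is independent of $P_0\dots P_k$, and by (a) we get $R\sim P_i$ for
all $i$. So the equivalence relation generated by $\sim$ is
${\sim}\circ{\sim}$, which is type-definable. Let $[P]$ be the class of $P$.
Choosing $R$ in this way and using (a) once more, we find:
\begin{enumerate}
\item[(d)] If $[P]=[Q]$, and $u\ind P$ or $u'\ind P$, then $P\sim Q$.
\end{enumerate}
Assertion (3) follows from (c). If $P\sim Q$, then each of $x$ and $x'$ is
independent of $Q$, hence of $h=[P]$. Now take an $h$-independent
$h$-conjugate $Q$ of $P$. Then $P\sim Q$ by (d), so $x'\in\bdd(xQ)$, and
therefore $x'\in\bdd(xh)$. With its mirror image, this proves (1).

On the set of classes, define $\star$ by the formula in (2). By (1) and
sliding, $x,x',x''$ are independent if and only if $[x,x'],[x',x''],x'$ are. So
the independence theorem gives a representing triple for any two independent
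classes $h_1,h_2$. Two such triples yield the same product, by (d) and (b)
applied to each of them and a third triple independent of both over $h_1h_2$.
The product is independent of each factor, by sliding. Three independent
classes can be written $[x_0,x_1],[x_1,x_2],[x_2,x_3]$ with independent $x_i$,
by a further amalgamation at $x_2$; this gives associativity. Finally, two
independent classes can be represented with a common first, or a common
second, coordinate independent of both; this gives the two divisions. So Fact
\ref{chunk} applies.\end{proof}

\begin{theorem}\label{gc} Let $(e_{12},e_{23},e_{13},x_1,x_2,x_3)$ be a group
configuration over a set $A$ in a supersimple theory. Then there are a model
$M\supseteq A$ independent of it over $A$, an $M$-definable group $G$ with a
transitive $M$-definable action on a definable set $\Omega$, and elements
$g_{ij}\in G$ and $s_i\in\Omega$, such that over $M$:
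\begin{enumerate}
\item $g_{12}$ and $g_{23}$ are independent generics, $g_{13}=g_{12}g_{23}$,
and $s_i=g_{ij}s_j$ for $i<j$;
\item $g_{ij}$ is interalgebraic with $e_{ij}$, and $s_i$ with $x_i$.
\end{enumerate}\end{theorem}
\begin{proof} We may name $A$, and any parameters independent of the
configuration; in particular we name $B$ as above. Use Lemma \ref{dup} to
extend the marked simplex $(E_{ij})$ to vertices $1,2,3,w_1,w_2,w_3$, where
$w_1=0$ and $w_2,w_3$ are copies of $0$. Put $y_i=e_{w_i1}$ and
$h_{ij}=[y_i,y_j]$. The $y_i$ are independent, so $h_{12}h_{23}=h_{13}$. The
vertex $2$ is a cone over the path $w_i\,1\,w_j$, whence
$$h_{ij}\in\bdd(e_{w_i1}e_{w_j1})\cap\bdd(e_{w_i2}e_{w_j2})=\bdd(e_{w_iw_j}).$$
As $e_{w_iw_j}$ is independent of $y_i$ and bounded over $y_ih_{ij}$, it is
interbounded with $h_{ij}$. All our edges are bounded over finitely many
imaginaries, so the group of Lemma \ref{group} has ordinal rank.

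By the independence theorem there is a model $M_0$, independent of the marked
simplex, over which $y_1,y_2,y_3$ have the same type. Likewise there is
$y\models p_{01}$ independent of $M_0y_1y_2y_3$ such that $\tp(y_iy/M_0)$ does
not depend on $i$. So $h_{ij}=[y_i,y][y_j,y]^{-1}$ lies in the connected
component over $M_0$. By Theorem \ref{elim}, after an independent enlargement
of $M_0$ the $h_{ij}$ are interbounded with generic elements $g_{ij}$ of a
definable group $G$, where $g_{12}g_{23}=g_{13}$. The triple
$(e_{1w_1},e_{2w_2},e_{3w_3})$ is independent of the configuration, and also of
the triangle $w_1w_2w_3$. Name its bounded closure over $M_0$. Then $e_{ij}$
is interalgebraic with $g_{ij}$, which is still generic. So we may assume
$e_{ij}=g_{ij}$ for $i<j$. Put $g_{ji}=g_{ij}^{-1}$.

To find the action, apply Lemma \ref{dup} to the vertex $2$ of the
configuration. We get a conjugate $(k_1,k_3,t)$ of $(g_{12},g_{32},x_2)$; put
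$k_2=g_{21}k_1$. Then $k_1,k_2,k_3$ are independent generics over $t$, with
$k_i=g_{ij}k_j$. The new edge is bounded over $k_1k_2$ and over $k_2k_3$,
hence over $k_2$. So $x_i\in\bdd(tk_i)$ for all $i$. Since
$x_2\ind g_{13}x_1$, the element $t$ is independent of the configuration, and
we name $\bdd(t)$. Put
$$S_i=\{s\in G:\text{there is }(k,x)\text{ with }k\ind s\text{ and }
(k,x)\equiv(ks,x)\equiv(k_i,x_i)\}.$$
By the independence theorem $S_i$ satisfies the hypothesis of Fact
\ref{groups}(2), so $H_i=S_i\cdot S_i$ is a type-definable group. Take a
generic $s$ of $H_i$, with witness $(k,x)$. Then $ks\ind_{kH_i}k$ by rank, and
$x\in\bdd(k)\cap\bdd(ks)$. Hence $x_i\in\bdd(k_iH_i)\subseteq\bdd(k_iH)$,
where $H=H_1\cap H_2\cap H_3$.

Conversely, let $D$ be the bounded closure of the configuration, and let
$(k_1',k_2',k_3')$ be a $D$-independent $D$-conjugate of $(k_1,k_2,k_3)$. Then
$s=k_i^{-1}k_i'$ does not depend on $i$. As $k_i\ind_{x_i}D$, we have
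$k_i\ind_{x_i}k_i'$ and $k_ik_i'\ind_{x_i}D$. So for $j\ne i$ the element
$g_{ji}$, and with it $k_j=g_{ji}k_i$, is generic over $k_i,k_i'$. Thus
$k_j\ind s$, and $s\in S_j$, for every $j$. Therefore
$$k_iH=k_i'H\in\bdd(k_i)\cap\bdd(k_i')=\bdd(x_i).$$
By Fact \ref{groups}(4), $H$ has bounded index in a definable subgroup $H^+$
of $G$. We may choose it over a model $M$ independent of $k_1k_2k_3$. Put
$\Omega=G/H^+$ and $s_i=k_iH^+$.\end{proof}

\section{One-basedness}
A type over $A$ is one-based if each tuple $\bar a$ of its realizations is
independent of any $C\supseteq A$ over $\bdd(\bar aA)\cap\bdd(C)$. We use two
theorems of Wagner: types analysable in one-based types are one-based
\cite{wa04}, and one-based groups are bounded-by-abelian-by-bounded
\cite{wa01}.

\begin{corollary}\label{abelian} Let $(a,b,c)$ be a triangle of imaginaries
over $A$, with $\tp(a/A)$ analysable in one-based types. Then over some model
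independent of $abc$ over $A$, its terms are interalgebraic with $g$, $h$ and
$g+h$, where $g$ and $h$ are independent generics of a definable abelian
group.\end{corollary}
\begin{proof} Name $\bdd(A)$, and let $a'c'$ be a $b$-independent
$b$-conjugate of $ac$. Put $e=\bdd(aa')\cap\bdd(cc')$; having ordinal rank, it
is interbounded with an imaginary. By one-basedness $aa'\ind_ecc'$. Any three
of $a,a',c,c'$ are independent and bound the fourth, so $(a,a',e)$ and
$(c,c',e)$ are triangles. Thus $a,b,c,a',c',e$ form a simplex on four
vertices. It is a group configuration, with edges $a,b,c$ and marks $e,a',c'$.
Take $G$ from Theorem \ref{gc}.

Every type in $G$ is internal to the generic type $\tp(g_{12}/M)$, so $G$ is
one-based. Hence it has a type-definable subgroup of bounded index whose set
of commutators is bounded, and so finite. By Fact \ref{groups}(4) and
compactness, some definable normal subgroup $G_1$ of finite index has finitely
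many commutators. Its derived subgroup $G_1'$ is therefore finite. Enlarging
$M$ independently, we may assume that $G_1$ is $M$-definable. Choose
$m_i\in G(M)$ with $m_ig_{ij}m_j^{-1}\in G_1$, and pass to
$G_1/G_1'$.\end{proof}

\begin{corollary}\label{trivial} Let $T$ be supersimple.
\begin{enumerate}
\item A one-based type of $\SU$-rank $1$ with non-trivial pregeometry is
non-orthogonal to a generic type of a definable abelian group of $\SU$-rank
$1$.
\item If three tuples whose types over $A$ are analysable in one-based types
are pairwise independent but dependent over $A$, then $T$ interprets an
infinite abelian group.
\end{enumerate}
In particular, a one-based supersimple theory is trivial if and only if it
interprets no infinite group.\end{corollary}
\begin{proof} For (1), take a minimal dependent set of at least three
realizations, and name all but three of them. What remains is a triangle, and
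Corollary \ref{abelian} applies.

For (2), name $\bdd(A)$. By finite character we may assume that the tuples
are imaginaries $a,b,c$. Put $a_0=\bdd(a)\cap\bdd(bc)$, and define $b_0$ and
$c_0$ similarly. By one-basedness $a\ind_{a_0}bc$, so $a_0$ is unbounded. As
$c_0\in\bdd(ab)$, the same independence gives $c_0\in\bdd(a_0b)$, and then
$b\ind_{b_0}ac$ gives $c_0\in\bdd(a_0b_0)$. By symmetry $(a_0,b_0,c_0)$ is a
triangle. Its terms are interbounded with imaginaries, and we conclude by
Corollary \ref{abelian}.

Conversely, two independent generics of an infinite definable group, together
with their product, witness non-triviality.\end{proof}

\begin{thebibliography}{99}
\bibitem{by} I. Ben-Yaacov, {\em Group configurations and germs in simple
theories}, J. Symbolic Logic 67 (2002), 1581--1600.
\bibitem{btw} I. Ben-Yaacov, I. Toma\v si\'c and F. O. Wagner, {\em
Constructing an almost hyperdefinable group}, J. Math. Log. 4 (2004), 181--212.
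\bibitem{bu} S. Buechler, {\em Lascar strong types in some simple theories},
J. Symbolic Logic 64 (1999), 817--824.
\bibitem{bpw} S. Buechler, A. Pillay and F. O. Wagner, {\em Supersimple
theories}, J. Amer. Math. Soc. 14 (2001), 109--124.
\bibitem{dk} T. de Piro and B. Kim, {\em The geometry of 1-based minimal
types}, Trans. Amer. Math. Soc. 355 (2003), 4241--4263.
\bibitem{dkm} T. de Piro, B. Kim and J. Millar, {\em Constructing the
hyperdefinable group from the group configuration}, J. Math. Log. 6 (2006),
121--139; numbering as in arXiv:math/0508583.
\bibitem{gl} W. T. Gowers and J. Long, {\em Partial associativity and rough
approximate groups}, Geom. Funct. Anal. 30 (2020), 1583--1647.
\bibitem{hr} E. Hrushovski, {\em Contributions to stable model theory}, PhD
thesis, University of California, Berkeley, 1986.
\bibitem{kim} B. Kim, {\em Recovering the hyperdefinable group action in the
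group configuration theorem}, J. Symbolic Logic 75 (2010), 12--24.
\bibitem{pi} A. Pillay, {\em Geometric Stability Theory}, Oxford University
Press, 1996.
\bibitem{sh} Z. Shami, {\em Definability in low simple theories}, J. Symbolic
Logic 65 (2000), 1481--1490.
\bibitem{tw} I. Toma\v si\'c and F. O. Wagner, {\em Applications of the group
configuration theorem in simple theories}, J. Math. Log. 3 (2003), 239--255.
\bibitem{wa00} F. O. Wagner, {\em Simple Theories}, Kluwer, 2000.
\bibitem{wa01} F. O. Wagner, {\em Hyperdefinable groups in simple theories},
J. Math. Log. 1 (2001), 125--172.
\bibitem{wa04} F. O. Wagner, {\em Some remarks on one-basedness}, J. Symbolic
Logic 69 (2004), 34--38.
\end{thebibliography}

\end{document}
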